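\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{The spectral edge of nonamenable subfactors and tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a self-conjugate object of a rigid C*-tensor category, and suppose that the norm $\rho$ of its fusion graph is smaller than its dimension. We show that the spectral measure of the fusion graph vanishes at $\rho$ at least as fast as the Sato--Tate measure vanishes at its endpoints. Consequently the unit object occurs $O(\rho^n n^{-3/2})$ times in $X^{\otimes n}$. The exponent is best possible, and the constants are explicit and independent of the category. We deduce a sharp bound for the higher relative commutants of every extremal subfactor with nonamenable standard invariant. The proof rests on a differential inequality for the Green function, obtained from a completely positive operator on the natural endomorphisms of the tensor product functor.
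\end{abstract}

\maketitle

\section{Introduction}

Let $\cC$ be a rigid C*-tensor category with simple unit $\one$, let $I$ be the set of its simple objects up to isomorphism, and let $d$ be its intrinsic dimension function. Such categories arise from discrete groups, from compact groups and quantum groups, and from subfactors of finite index. We write $UV$ for $U\otimes V$ and put $N_{UV}^W=\dim\Hom(W,UV)$. The \emph{fusion graph} of a nonzero self-conjugate object $X$ has vertex set $I$ and adjacency matrix $\Gamma_X=(N_{XU}^V)_{U,V}$. This matrix is a self-adjoint operator on $\ell^2(I)$, and its spectral measure $\nu_X$ at the vertex $\one$ has moments
\[
m_n(X)=\int t^n\,d\nu_X(t)=\dim\Hom(\one,X^{n}).
\]
One always has $\|\Gamma_X\|\le d(X)$, and we call $X$ \emph{nonamenable} if the inequality is strict; see \cite{Popa94,HI} and \cite[Section 2.7]{NT}.

For the standard representation of $\mathrm{SU}(2)$ or of $\mathrm{SU}_q(2)$, the measure $\nu_X$ is the Sato--Tate measure $\frac1{2\pi}\sqrt{4-t^2}\,dt$. It gives mass $\asymp\varepsilon^{3/2}$ to $[2-\varepsilon,2]$, and $m_{2n}(X)\asymp 4^nn^{-3/2}$. If $\cC$ is the category of Hilbert spaces graded by a discrete group, then the fusion graph is a Cayley graph, and $m_n(X)/d(X)^n$ is the return probability of simple random walk. In that setting the exponent $3/2$ is the subject of a folklore conjecture, recorded by Tang \cite{Tang}.

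\begin{conj}\label{folklore}
For simple random walk on a transient vertex-transitive graph with spectral radius $r$, the probability of return at time $n$ is $O(r^nn^{-3/2})$.
\end{conj}

For amenable groups this follows from the work of Varopoulos (see \cite{Woess}). For nonamenable groups, Guivarc'h \cite{Guivarch} proved the weaker statement that the Green function converges at the spectral radius. The exponent is exactly $3/2$ for nonelementary hyperbolic groups, by Lalley \cite{Lalley}, Gou\"ezel and Lalley \cite{GL}, and Gou\"ezel \cite{Gouezel}. Tang proved the conjecture for graphs with a closed, transitive, amenable and nonunimodular group of automorphisms.

Our subject is the corresponding question for general tensor categories: is
\begin{equation}\label{question}
m_n(X)\ll \|\Gamma_X\|^n\,n^{-3/2}
\end{equation}
for every nonamenable $X$? The order of $m_n(X)$ has been computed in families whose fusion rules are explicit, such as compact Lie groups and their deformations \cite{Biane} and free quantum groups \cite{BV}. Related growth problems are studied in \cite{COT,LTV}. In subfactor theory, local obstructions exclude particular infinite principal graphs \cite{Haagerup,Popa95}. We know of no earlier result that gives a negative power of $n$ in \eqref{question}, or the analogue of Guivarc'h's theorem, for all nonamenable objects.

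Two features separate \eqref{question} from Conjecture \ref{folklore}. First, a fusion graph need not have any symmetry, and it can be a half-line even though $X$ is nonamenable. Second, \eqref{question} is false for fusion rings equipped with a dimension function. In the representation ring of $\mathrm{O}(2)$, fix $q>1$, give the $k$th two-dimensional representation the dimension $q^k+q^{-k}$, and give the two characters the dimension $1$. This is a dimension function, and the standard representation $X$ satisfies $\|\Gamma_X\|=2<q+q^{-1}$. However, $m_{2n}(X)=\frac12\binom{2n}{n}\asymp4^nn^{-1/2}$. A proof of \eqref{question} must therefore use the morphisms of $\cC$.

We prove \eqref{question} in full generality, with constants that do not depend on the category.

\begin{thm}\label{main}
Let $X$ be a nonzero self-conjugate object of a rigid C*-tensor category with simple unit. Suppose that $\|\Gamma_X\|\le\rho<d(X)$, and put $\delta=1-\rho^2/d(X)^2$. Then, for all $\varepsilon>0$,
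\begin{equation}\label{edge}
\nu_X\big([\rho-\varepsilon,\rho]\big)\le16\left(\frac{\rho\,\varepsilon}{\delta}\right)^{3/2}.
\end{equation}
Moreover, for all $n\ge1$,
\begin{equation}\label{moments}
\rho^{-1}m_{2n+1}(X)\le m_{2n}(X)\le\frac{22\,\rho^{2n+6}}{(\delta n)^{3/2}},
\end{equation}
and
\begin{equation}\label{green}
\sum_{n\ge0}m_n(X)\rho^{-n}\le\frac{7\rho^2}{\delta}.
\end{equation}
\end{thm}

The exponent $3/2$ is attained by $\mathrm{SU}_q(2)$ for $0<q<1$. When $\cC$ comes from a discrete group, \eqref{moments} is the statement of Conjecture \ref{folklore} for nonamenable Cayley graphs. We do not treat amenable objects, for which \eqref{question} can fail, as it does for $\Z$ and $\Z^2$.

By \eqref{green}, if the series $\sum m_n(X)\|\Gamma_X\|^{-n}$ diverges, then $d(X)=\|\Gamma_X\|$. This extends the familiar fact that a finite principal graph determines the index. For subfactors the theorem takes the following form.

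\begin{cor}\label{subfactor}
Let $N\subset M$ be an extremal inclusion of $\mathrm{II}_1$ factors of finite index, with Jones tower $N\subset M=M_0\subset M_1\subset\cdots$ and principal graph $\Gamma$. If $\|\Gamma\|^2<[M:N]$, then for all $n\ge1$,
\[
\dim(N'\cap M_{n-1})\le 22\left(1-\frac{\|\Gamma\|^2}{[M:N]}\right)^{-3/2}\frac{\|\Gamma\|^{2n+6}}{n^{3/2}}.
\]
\end{cor}

The order in $n$ is attained at every index greater than $4$ by Popa's subfactors with principal graph $A_\infty$ \cite{Popa93}. The theorem also forces positive eigenvectors of the fusion graph to grow. Let $I_L$ be the set of vertices at distance at most $L$ from $\one$.

\begin{cor}\label{growth}
Suppose that $X$ generates $\cC$, and that $\xi:I\to(0,\infty)$ satisfies $\xi(\one)=1$ and $\Gamma_X\xi=\rho\,\xi$ with $\rho<d(X)$. Then, with $\delta$ as above, for all integers $L\ge0$,
\[
\sum_{U\in I_L}\xi(U)^2\ge\frac{\delta^{3/2}}{182\,\rho^3}\,(L+1)^3 .
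\]
In particular, the Hopf algebra of a compact quantum group that is not of Kac type has Gelfand--Kirillov dimension at least $3$.
\end{cor}

\section{A differential inequality for the Green function}

For hyperbolic groups, the exponent $3/2$ is derived in \cite{GL,Gouezel} from a comparison between the second derivative of the Green function and the cube of its first derivative. We establish one side of this comparison for every nonamenable object. The main device is the geometric mean of two positive supersolutions, which is a standard source of Hardy inequalities \cite{DFP,KPP}. We apply it to operators on natural transformations, similar to those used by Neshveyev and Yamashita \cite{NY} for Poisson boundaries.

We begin with the facts about tensor categories that we need, all of which can be found in \cite{LR} or \cite[Section 2.2]{NT}. We take $\cC$ to be strict and closed under direct sums and subobjects. Each object $Y$ has a conjugate $\bar Y$ and a standard solution $R_Y:\one\to\bar YY$, $\bar R_Y:\one\to Y\bar Y$ of the conjugate equations
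\begin{equation}\label{conjugate}
(\bar R_Y^*\otimes1_Y)(1_Y\otimes R_Y)=1_Y,\qquad (R_Y^*\otimes1_{\bar Y})(1_{\bar Y}\otimes\bar R_Y)=1_{\bar Y}.
\end{equation}
Standard solutions are unique up to unitary equivalence and are preserved by direct sums and tensor products, and $(\bar R_Y,R_Y)$ is a standard solution for $\bar Y$. The formula
\[
\Tr_Y(S)=R_Y^*(1\otimes S)R_Y=\bar R_Y^*(S\otimes1)\bar R_Y
\]
defines a positive functional on $\End(Y)$ with $\Tr_Y(1)=d(Y)$, and $\Tr(SS')=\Tr(S'S)$ whenever both products are defined. We write $\tr=\Tr_Y/d(Y)$. The same formulas define left and right partial traces $\Tr_Y\otimes\id$ and $\id\otimes\Tr_Y$. They are positive, commute with one another, and preserve $\Tr$. Finally, Frobenius reciprocity gives $N_{YU}^V=N_{\bar YV}^U=N_{\bar U\bar Y}^{\bar V}$.

For $f:I\to\R$ and an object $Z$, let $f_Z$ be the central element of $\End(Z)$ that acts by $f(U)$ on the $U$-isotypic component. Put
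\[
P_Yf(U)=\tr(f_{YU})=\sum_{U'\in I}\frac{N_{YU}^{U'}\,d(U')}{d(Y)d(U)}\,f(U')\qquad(U\in I).
\]
Then
\begin{equation}\label{partial}
(\Tr_Y\otimes\id)(f_{YZ})=d(Y)\,(P_Yf)_Z .
\end{equation}
Indeed, both sides are natural in $Z$, and for simple $Z$ they are scalars with the same trace. If $f(\bar U)=f(U)$ for all $U$, then we also have
\begin{equation}\label{right}
\tr(f_{U\bar Y})=P_Yf(\bar U).
\end{equation}

Let $\cA$ be the $*$-algebra of natural endomorphisms of the functor $\otimes$. An element of $\cA$ is an arbitrary family $F_{U,V}\in\End(UV)$, indexed by $U,V\in I$ and extended by naturality to all pairs of objects. It is positive if every $F_{U,V}$ is positive. For each object $Y$ we define a completely positive map $\Phi_Y:\cA\to\cA$ by
\[
(\Phi_YF)_{U,V}=(1_U\otimes R_Y^*\otimes1_V)\,F_{U\bar Y,\,YV}\,(1_U\otimes R_Y\otimes1_V).
\]
The next lemma is proved in the appendix.

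\begin{lemma}\label{Phi}
The maps $\Phi_Y$ have the following properties.
\begin{itemize}
\item[(a)] $\Phi_Y$ depends only on the isomorphism class of $Y$, and
\[
\Phi_\one=\id,\qquad\Phi_{Y\oplus Y'}=\Phi_Y+\Phi_{Y'},\qquad\Phi_Y\Phi_{Y'}=\Phi_{Y'Y}.
\]
\item[(b)] Let $k:I\to[0,\infty)$, and for positive $F,F'\in\cA$ put
\[
\langle F,F'\rangle_k=\sum_{U,V\in I}d(U)d(V)\Tr\big(k_{UV}\,F_{U,V}\,F'_{U,V}\big)\in[0,\infty].
\]
Then $\langle F,\Phi_YF'\rangle_k=\langle\Phi_{\bar Y}F,F'\rangle_k$.
\end{itemize}
\end{lemma}

Since $k_{UV}$ is central and positive, every term in (b) is nonnegative. The pairing is therefore additive and increasing in each argument.

From now on $X$, $\rho$ and $\delta$ are as in Theorem \ref{main}, and we write $\nu=\nu_X$ and $m_n=m_n(X)$. Note that $\rho^2\ge m_2\ge1$. Passing to the subcategory generated by $X$ does not change $\nu$ and does not increase $\|\Gamma_X\|$, so we assume that $X$ generates $\cC$. Write $X=\bigoplus_Y c_YY$, where $Y$ runs over the distinct simple summands of $X$ and $c_Y\ge1$.

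Fix $z>\rho$. The Green function of the fusion graph is
\[
g(U)=(z-\Gamma_X)^{-1}(U,\one)=\sum_{n\ge0}z^{-n-1}\dim\Hom(U,X^n).
\]
It is strictly positive and satisfies $g(\bar U)=g(U)$ and $\Gamma_Xg\le zg$. For $\varphi=g/d$, the last inequality reads
\begin{equation}\label{super}
d(X)P_X\varphi\le z\varphi .
\end{equation}
Put
\[
G=\int\frac{d\nu(t)}{z-t},\qquad B=\int\frac{d\nu(t)}{(z-t)^2},\qquad T=\int\frac{d\nu(t)}{(z-t)^3}.
\]
Expanding in powers of $1/z$ and using $\dim\Hom(X^i,X^j)=m_{i+j}$, we find
\begin{equation}\label{GBT}
G=g(\one),\qquad B=\sum_{i,j\ge0}\frac{m_{i+j}}{z^{i+j+2}}=\sum_Ug(U)^2,\qquad T=\sum_{U,V,W}N_{UV}^W\,g(U)g(V)g(W).
\end{equation}

We need two estimates for $\varphi$. The first is a form of the minimum principle.

\begin{lemma}\label{supermult}
For all $U,V\in I$ we have $\varphi_{UV}\ge G^{-1}\varphi(U)\varphi(V)\,1_{UV}$.
\end{lemma}

\begin{proof}
Fix $V$, and for $U\in I$ let $\lambda(U)$ be the least eigenvalue of $\varphi_{UV}$. The inequality $\lambda_Z\otimes1_V\le\varphi_{ZV}$ holds for simple $Z$, and hence for all $Z$. Take $Z=XU$ and apply $\Tr_X\otimes\id$. By \eqref{partial} and \eqref{super},
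\[
d(X)P_X\lambda(U)\,1_{UV}\le d(X)(P_X\varphi)_{UV}\le z\,\varphi_{UV}.
\]
Thus $d(X)P_X\lambda\le z\lambda$, which means that the positive function $h=d\cdot\lambda$ satisfies $h\ge z^{-1}\Gamma_Xh$.

Let $w(U)$ be the sum of $z^{-\mathrm{length}}$ over the walks in the fusion graph that start at $U$ and end at their first visit to $\one$. Iterating the inequality for $h$, and stopping each walk when it reaches $\one$, gives $h(U)\ge w(U)h(\one)$. Splitting walks at their first visit to $\one$ gives $g(U)=w(U)G$. Since $h(\one)=\varphi(V)$, we conclude that $\lambda(U)\ge G^{-1}\varphi(U)\varphi(V)$.
\end{proof}

The second estimate is where nonamenability enters. Put
\[
a=\sqrt\varphi,\qquad h_Y=\frac{P_Ya}{a},\qquad H_Y=\frac1B\sum_{U\in I}g(U)^2h_Y(U),\qquad\kappa=\frac{\delta}{4\rho}.
\]

\begin{lemma}\label{variance}
We have $\sum_Yc_Y\,d(Y)H_Y^2\le z-\kappa$.
\end{lemma}

\begin{proof}
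Fix a simple summand $Y$ of $X$. Choose a random pair $(U,U')\in I^2$ with law
\[
\frac{g(U)^2}{B}\cdot\frac{N_{YU}^{U'}\,d(U')}{d(Y)d(U)}=\frac{\varphi(U)^2\,d(U)d(U')\,N_{YU}^{U'}}{B\,d(Y)},
\]
and let $r=\varphi(U')/\varphi(U)$. Then $\E\sqrt r=H_Y$. Since $\sum_Ud(U)N_{YU}^{U'}=d(Y)d(U')$, we have $\E r^2=1$. Let
\[
\psi_Y=\E r=\frac1{B\,d(Y)}\sum_{U,U'}N_{YU}^{U'}\,g(U)g(U'),
\]
so that $0\le\psi_Y\le1$.

If $N_{YU}^{U'}\ne0$, then $g(U')\le(\Gamma_Xg)(U)\le zg(U)$ and $d(U)\le d(Y)d(U')$. Hence $r\le z\,d(Y)$. Taking an independent copy $r'$ of $r$, we obtain
\[
1-\psi_Y^2=\tfrac12\E(r-r')^2\le4z\,d(Y)\cdot\tfrac12\E\big(\sqrt r-\sqrt{r'}\big)^2=4z\,d(Y)\big(\psi_Y-H_Y^2\big).
\]
Summing over $Y$ gives
\begin{equation}\label{sumY}
\sum_Yc_Y\,d(Y)H_Y^2\le\sum_Yc_Y\,d(Y)\psi_Y-\frac1{4z}\sum_Yc_Y(1-\psi_Y^2).
\end{equation}
The first sum on the right equals $\langle\Gamma_Xg,g\rangle/\|g\|^2$, which is at most $\rho$. As $\sum_Yc_Yd(Y)=d(X)$, it follows that $\psi_Y\le\rho/d(X)$ for some $Y$, so the second sum is at least $\delta$. Thus \eqref{sumY} is at most $\rho-\delta/(4z)$. This is at most $z-\delta/(4\rho)$, because $z>\rho\ge1\ge\delta$.
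\end{proof}

We can now prove the inequality on which Theorem \ref{main} rests.

\begin{prop}\label{key}
For every $z>\rho$ we have $GT\ge\kappa^2B^3$.
\end{prop}

\begin{proof}
Define $u\in\cA$ by $u_{U,V}=a_U\otimes a_V$. We first show that $\Phi_Xu\le zu$. Fix $U,V\in I$. For any $s>0$, the inequality between the arithmetic and geometric means of commuting positive operators gives
\[
u_{U\bar X,\,XV}\le\frac s2\,\varphi_{U\bar X}\otimes1_{XV}+\frac1{2s}\,1_{U\bar X}\otimes\varphi_{XV}.
\]
Compress this by $1_U\otimes R_X\otimes1_V$. On the right this produces the partial traces $(\id\otimes\Tr_{\bar X})(\varphi_{U\bar X})$ and $(\Tr_X\otimes\id)(\varphi_{XV})$, which are scalars. By \eqref{partial}, \eqref{right} and \eqref{super},
\[
(\Phi_Xu)_{U,V}\le\frac s2\,d(X)P_X\varphi(\bar U)+\frac1{2s}\,d(X)P_X\varphi(V)\le\frac z2\Big(s\varphi(U)+\frac{\varphi(V)}s\Big).
\]
For $s=a(V)/a(U)$ the right side is $z\,a(U)a(V)$. Hence
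\[
y=zu-\Phi_Xu
\]
is a positive element of $\cA$.

We use the pairing of Lemma \ref{Phi}(b) with $k=\varphi$. Since $\Tr(\varphi_{UV})=\sum_WN_{UV}^Wg(W)$, we see from \eqref{GBT} that $\langle u,u\rangle_\varphi=T$. For every $n\ge1$,
\[
u=\sum_{i<n}z^{-i-1}\Phi_X^iy+z^{-n}\Phi_X^nu\ \ge\ \sum_{i<n}z^{-i-1}\Phi_X^iy.
\]
The map $\Phi_X$ is symmetric for the pairing, because $X\cong\bar X$. By Lemma \ref{Phi}(a) we also have $\Phi_X^{j}y=\Phi_{X^j}y\ge m_j\,y$, since $X^j$ contains $m_j$ copies of $\one$. Therefore
\[
T\ge\sum_{i,j<n}z^{-i-j-2}\langle y,\Phi_X^{i+j}y\rangle_\varphi\ge\langle y,y\rangle_\varphi\sum_{i,j<n}\frac{m_{i+j}}{z^{i+j+2}}.
\]
Letting $n\to\infty$, we obtain
\begin{equation}\label{TB}
T\ge B\,\langle y,y\rangle_\varphi.
\end{equation}

To bound $\langle y,y\rangle_\varphi$ from below, we compute the trace of $y_{U,V}$. For simple $Y$,
\[
\Tr\big((\Phi_Yu)_{U,V}\big)=R_Y^*\Big((\Tr_U\otimes\id)(a_{U\bar Y})\otimes(\id\otimes\Tr_V)(a_{YV})\Big)R_Y .
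\]
The two partial traces are endomorphisms of $\bar Y$ and of $Y$, and so are scalars. Taking their traces and using \eqref{right} shows that they equal $d(U)P_Ya(\bar U)$ and $d(V)P_Ya(V)$. Since $R_Y^*R_Y=d(Y)$, it follows that
\[
\tr(y_{U,V})=a(U)a(V)\,\eta(U,V),\qquad\text{where}\quad\eta(U,V)=z-\sum_Yc_Y\,d(Y)\,h_Y(\bar U)h_Y(V).
\]
By Lemma \ref{supermult} and the inequality $\tr(y_{U,V}^2)\ge(\tr y_{U,V})^2$,
\[
\langle y,y\rangle_\varphi=\sum_{U,V}d(U)^2d(V)^2\tr\big(\varphi_{UV}\,y_{U,V}^2\big)\ge\frac1G\sum_{U,V}g(U)^2g(V)^2\,\eta(U,V)^2 .
\]
The mean of $\eta$ with respect to the probability measure $B^{-2}g(U)^2g(V)^2$ is $z-\sum_Yc_Yd(Y)H_Y^2$, which is at least $\kappa$ by Lemma \ref{variance}. The Cauchy--Schwarz inequality now gives $\langle y,y\rangle_\varphi\ge\kappa^2B^2/G$, and the proposition follows from \eqref{TB}.
\end{proof}

\section{Proof of Theorem \ref{main} and its corollaries}

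We now let $z$ vary in $(\rho,\infty)$. The function $G$ decreases to $0$ as $z\to\infty$, and
\[
G'=-B,\qquad B'=-2T,\qquad B\ge G^2,
\]
the last by the Cauchy--Schwarz inequality. We integrate Proposition \ref{key} twice, first to bound $G$ and then to bound $B$.

For the first step, the proposition gives
\[
\Big(\frac1B\Big)'=\frac{2T}{B^2}\ge\frac{2\kappa^2B}{G}=-2\kappa^2(\log G)'.
\]
Given $z>\rho$, choose $z_1>z$ with $G(z_1)=e^{-1/2}G(z)$, and integrate from $z$ to $z_1$. This yields
\[
\kappa^2\le\frac1{B(z_1)}\le\frac1{G(z_1)^2}=\frac e{G(z)^2}.
\]
Hence
\begin{equation}\label{Gbound}
G(z)\le\sqrt e/\kappa\qquad(z>\rho).
\end{equation}
Since $G(z)=\sum_nm_nz^{-n-1}$ and $4\sqrt e<7$, letting $z$ decrease to $\rho$ proves \eqref{green}.

For the second step, the proposition and \eqref{Gbound} give
\[
\Big(\frac1{B^2}\Big)'=\frac{4T}{B^3}\ge\frac{4\kappa^2}{G}\ge\frac{4\kappa^3}{\sqrt e},
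\qquad\text{so that}\qquad
B(z)\le\frac{e^{1/4}}{2\kappa^{3/2}(z-\rho)^{1/2}}.
\]
Take $z=\rho+\varepsilon/3$. On $[\rho-\varepsilon,\rho]$ we have $z-t\le4\varepsilon/3$, and therefore
\[
\nu\big([\rho-\varepsilon,\rho]\big)\le\frac{16\varepsilon^2}9\,B(z)\le\frac{8\sqrt3\,e^{1/4}}9\Big(\frac\varepsilon\kappa\Big)^{3/2}\le2\Big(\frac\varepsilon\kappa\Big)^{3/2}.
\]
As $\kappa=\delta/(4\rho)$, this is \eqref{edge}.

It remains to bound the moments. Suppose first that $\Gamma_X$ is a positive operator, so that $\nu$ is supported on $[0,\rho]$. Using $t^n\le\rho^ne^{-n(\rho-t)/\rho}$ and \eqref{edge}, we find
\begin{equation}\label{positive}
m_n(X)\le\rho^n\int_0^\infty\frac n\rho\,e^{-n\varepsilon/\rho}\,\nu\big([\rho-\varepsilon,\rho]\big)\,d\varepsilon\le\frac{12\sqrt\pi\,\rho^{n+3}}{(\delta n)^{3/2}}\le\frac{22\,\rho^{n+3}}{(\delta n)^{3/2}}.
\end{equation}
In general, we apply \eqref{positive} to the object $X^2$, for which $\Gamma_{X^2}=\Gamma_X^2$ is positive. Here $\rho$ is replaced by $\rho^2$, and $\delta$ by $1-\rho^4/d(X)^4\ge\delta$. This gives the second inequality in \eqref{moments}. The first holds because $\nu$ is supported on $[-\rho,\rho]$. Theorem \ref{main} is proved. \qed

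\begin{proof}[Proof of Corollary \ref{subfactor}]
Let $\cC$ be the category of $N$-$N$ bimodules generated by the self-conjugate bimodule $X=L^2(M)$. We use the standard dictionary between subfactors and bimodules \cite{Bisch,LR}. The simple objects of $\cC$ are the even vertices of the principal graph, and $\Gamma_X=\Gamma\Gamma^t$. Moreover $m_n(X)=\dim(N'\cap M_{n-1})$, and extremality gives $d(X)=[M:N]$. Now apply \eqref{positive} with $\rho=\|\Gamma\|^2$, noting that $\delta\ge1-\|\Gamma\|^2/[M:N]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{growth}]
By the Schur test, $\|\Gamma_X\|\le\rho$, so \eqref{edge} applies. We test $\xi$ against a Fej\'er kernel concentrated at $\rho$. Let $p$ be the polynomial of degree $L$ defined by
\[
p(\rho\cos\theta)=\left(\frac{\sin((L+1)\theta/2)}{(L+1)\sin(\theta/2)}\right)^2,
\]
and put $\varepsilon_0=2\rho/(L+1)^2$. Then $p(\rho)=1$, and $0\le p(t)\le\min\{1,\varepsilon_0/(\rho-t)\}$ for $-\rho\le t<\rho$. By \eqref{edge},
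\[
\int p^2\,d\nu\le\int_{\varepsilon_0}^\infty\frac{2\varepsilon_0^2}{\varepsilon^3}\,\nu\big([\rho-\varepsilon,\rho]\big)\,d\varepsilon\le64\Big(\frac{\rho\,\varepsilon_0}\delta\Big)^{3/2}\le\frac{182\,\rho^3}{\delta^{3/2}(L+1)^3}.
\]
The function $f(U)=p(\Gamma_X)(\one,U)$ is supported on $I_L$. It satisfies $\sum_Uf(U)^2=\int p^2\,d\nu$ and $\sum_Uf(U)\xi(U)=p(\rho)\xi(\one)=1$. The first assertion follows from the Cauchy--Schwarz inequality.

For the second, recall that the intrinsic dimension in the representation category of a compact quantum group is the quantum dimension \cite[Section 2.2]{NT}. If the quantum group is not of Kac type, it has a self-conjugate representation $X$ with $\dim X<d(X)$. Apply the first assertion to the category generated by $X$, with $\xi=\dim$ and $\rho=\dim X$. By the Peter--Weyl theorem, $\sum_{U\in I_L}(\dim U)^2$ is the dimension of the span of the products of at most $L$ matrix coefficients of $X$. This dimension is therefore $\gg L^3$.
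\end{proof}

\appendix
\section{Proof of Lemma \ref{Phi}}

\subsection{Sums and products}

The formula defining $(\Phi_YF)_{U,V}$ is natural in $U$ and $V$, so it is valid for all objects. Standard solutions are unique up to unitaries and $F$ is natural, so $\Phi_Y$ depends only on the isomorphism class of $Y$. Clearly $\Phi_\one=\id$.

Let $s,s'$ be the inclusions of $Y,Y'$ in $Y\oplus Y'$, and let $\bar s,\bar s'$ be the inclusions of $\bar Y,\bar Y'$ in $\bar Y\oplus\bar Y'$. We may take
\[
R_{Y\oplus Y'}=(\bar s\otimes s)R_Y+(\bar s'\otimes s')R_{Y'}.
\]
The cross terms in $\Phi_{Y\oplus Y'}F$ vanish, by the naturality of $F$ and because $s^*s'=0$. The remaining terms are $\Phi_YF$ and $\Phi_{Y'}F$. Similarly, we may take $R_{Y'Y}=(1_{\bar Y}\otimes R_{Y'}\otimes1_Y)R_Y$, and this gives $\Phi_Y\Phi_{Y'}=\Phi_{Y'Y}$. This proves (a).

\subsection{Symmetry}

Fix $U,V,U',V'\in I$. Let $v$ run over a basis of $\Hom(U',U\bar Y)$ consisting of isometries with orthogonal ranges, and let $w$ run over such a basis of $\Hom(V',YV)$. Put
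\[
\theta=(v^*\otimes w^*)(1_U\otimes R_Y\otimes1_V):UV\to U'V'.
\]
By naturality,
\begin{equation}\label{kraus}
(\Phi_YF')_{U,V}=\sum_{U',V',v,w}\theta^*F'_{U',V'}\,\theta .
\end{equation}
Let $\alpha=(d(U)/d(U'))^{1/2}$ and $\beta=(d(V)/d(V'))^{1/2}$, and define
\[
\tilde v=\alpha\,(v^*\otimes1_Y)(1_U\otimes R_Y):U\to U'Y,\qquad
\tilde w=\beta\,(1_{\bar Y}\otimes w^*)(R_Y\otimes1_V):V\to\bar YV'.
\]
For two basis elements $v_1,v_2$ we have
\[
\tilde v_1^*\tilde v_2=\alpha^2(\id\otimes\Tr_{\bar Y})(v_1v_2^*)=\frac{\Tr(v_2^*v_1)}{d(U')}\,1_U .
\]
Thus the $\tilde v$ are isometries with orthogonal ranges, and by Frobenius reciprocity they form a basis of $\Hom(U,U'Y)$. In the same way, the $\tilde w$ form such a basis of $\Hom(V,\bar YV')$. Taking $R_{\bar Y}=\bar R_Y$, we obtain as in \eqref{kraus} that
\begin{equation}\label{kraus2}
(\Phi_{\bar Y}F)_{U',V'}=\sum_{U,V,v,w}\tilde\theta^*F_{U,V}\,\tilde\theta,\qquad\text{where}\quad\tilde\theta=(\tilde v^*\otimes\tilde w^*)(1_{U'}\otimes\bar R_Y\otimes1_{V'}).
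\end{equation}
By \eqref{conjugate},
\[
\tilde\theta=\alpha\beta\,(1_U\otimes R_Y^*\otimes R_Y^*\otimes1_V)(v\otimes\bar R_Y\otimes w)=\alpha\beta\,(1_U\otimes R_Y^*\otimes1_V)(v\otimes w)=\alpha\beta\,\theta^*.
\]
Since $\theta\,k_{UV}=k_{U'V'}\,\theta$, the trace property gives
\[
d(U)d(V)\Tr\big(k_{UV}\,F_{U,V}\,\theta^*F'_{U',V'}\theta\big)=d(U')d(V')\Tr\big(k_{U'V'}\,\tilde\theta^*F_{U,V}\tilde\theta\,F'_{U',V'}\big).
\]
These terms are nonnegative, so we may sum them over $U,V,U',V',v,w$ in any order. By \eqref{kraus} and \eqref{kraus2}, the result is (b). \qed

\end{document}
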